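\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Conformal Willmore minimizers]{Minimizers of the Conformal Willmore Energy in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq3$, the conformal Willmore energy $\int_M|\Ao|^n\,d\mu$ of immersions into $\R^{n+m}$ attains its infimum in every nonempty homeomorphism class of closed orientable prime $n$-manifolds. This includes tori and products of two spheres. The minimizers we obtain are immersions of class $C^{1,\alpha}\cap W^{2,n}$. For manifolds without nonseparating spheres, the infimum is a sum of attained infima over a connected sum decomposition. These are the higher-dimensional counterparts of Simon's existence theorem for Willmore surfaces.
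\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $\x:M^n\to\R^{n+m}$ be an immersion of a closed connected manifold, and let $\Ao$ be the trace-free part of its second fundamental form $A$. The conformal Willmore energy of $\x$ is
\begin{equation}\label{eq:W}
\W(\x):=\int_M|\Ao|^n\,d\mu .
\end{equation}
The measure $|\Ao|^n\,d\mu$ is invariant under M\"obius transformations \cite{Che74}, and $\W$ vanishes only for round spheres. For a fixed codimension $m$, set
\[
\beta(M):=\inf\{\,\W(\x)\mid \x:M\to\R^{n+m}\text{ is a smooth immersion}\,\}\in[0,\infty].
\]
The basic variational question about $\W$ is whether there is a submanifold of least energy with prescribed topology.

For surfaces, \eqref{eq:W} is the classical Willmore functional up to normalization and a topological term. Simon \cite{Sim93} proved that a minimizing torus exists, and that the infimum in any genus is a sum of attained infima over a partition of the genus. Bauer--Kuwert \cite{BK03} then showed that the partition is trivial. Proofs based on conformal parametrizations were given by Kuwert--Li \cite{KL12} and Rivi\`ere \cite{Riv14}.

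For $n\geq3$, topological lower bounds for energies of this type are due to Pinkall \cite{Pin86} and Shiohama--Xu \cite{SX00}. Guo--Li--Wang \cite{GLW01} proved that suitable products of round spheres are stable critical points, and conjectured that they minimize $\W$ among hypersurfaces homeomorphic to $S^k\times S^{n-k}$. The compactness and existence theorems of Langer \cite{Lan85}, Breuning \cite{Bre15} and Mondino \cite{Mon14} require curvature in $L^p$ with $p>n$. The critical theory of Martino--Rivi\`ere \cite{MR25} requires bounds on derivatives of $A$, and the recent existence theorem of Mengesha \cite{Men26} concerns a different functional in ambient manifolds of positive Ricci curvature. To our knowledge, no existence theory for \eqref{eq:W} has been available in any dimension $n\geq3$.

Call a closed connected manifold $X$ \emph{prime} if, whenever a smooth connected sum $M_1\#M_2$ is homeomorphic to $X$, one of the summands is homeomorphic to $S^n$. Our main result is the following.

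\begin{theorem}\label{thm:prime}
Let $n\geq3$ and $m\geq1$. Let $X$ be a closed connected prime $n$-manifold other than the nonorientable $S^{n-1}$-bundle over $S^1$, and suppose that some smooth manifold homeomorphic to $X$ immerses in $\R^{n+m}$. Then there exist a smooth manifold $M$ homeomorphic to $X$, a number $\alpha\in(0,1)$, and an immersion $\x\in C^{1,\alpha}\cap W^{2,n}(M;\R^{n+m})$ such that
\[
\W(\x)=\inf\{\,\beta(M')\mid M'\text{ is homeomorphic to }X\,\}.
\]
\end{theorem}

\begin{remark}
Tori, hyperbolic manifolds and all other closed aspherical manifolds are prime. So are the products $S^k\times S^{n-k}$, $1\leq k\leq n-1$, and hence a minimizer exists in every class considered in the conjecture of Guo--Li--Wang. In dimension three, smooth structures are unique and every closed orientable manifold immerses in $\R^4$. Thus every closed orientable prime $3$-manifold has a minimizing immersion in $\R^4$.
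\end{remark}

The second half of Simon's theorem also extends, and it holds in the smooth category. By a \emph{nonseparating sphere} in $M$ we mean a smoothly embedded $S^{n-1}$ with connected complement. There is none if, for instance, $b_1(M)=0$.

\begin{theorem}\label{thm:sum}
Let $M^n$, $n\geq3$, be a closed connected smooth manifold which immerses in $\R^{n+m}$ and contains no nonseparating sphere. Then $M$ is diffeomorphic to a connected sum $M_1\#\cdots\#M_k$, $k\geq1$, such that
\[
\beta(M)=\beta(M_1)+\cdots+\beta(M_k)
\]
and each $\beta(M_i)$ is attained by an immersion of class $C^{1,\alpha}\cap W^{2,n}$ for some $\alpha>0$. In particular, $\beta(M)$ is attained if $\beta(M)<\beta(M')+\beta(M'')$ whenever $M=M'\#M''$ and neither summand is diffeomorphic to $S^n$.
\end{theorem}

\begin{remark}
We do not prove an analogue of the strict inequality of Bauer--Kuwert, and we treat nonseparating spheres only below an explicit energy level; see Theorem~\ref{thm:class}. For $n\geq3$ the Euler--Lagrange equation degenerates at umbilic points, and we claim no regularity beyond $C^{1,\alpha}\cap W^{2,n}$.
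\end{remark}

The outline of the argument is that of \cite{Sim93}: normalize a minimizing sequence by M\"obius transformations, compare it with competitors obtained by cutting and pasting, and deduce that its curvature decays in small balls. For surfaces, this rests on the Gauss--Bonnet theorem, the monotonicity formula with $\mathbf H\in L^2$, and Simon's graphical decomposition. Each of these has to be replaced.

The first difficulty is to produce a limit with the right topology when $A$ is only bounded in $L^n$. Here we use an idea of Han--Wang \cite{HW26}. In their work on tangent flows, they avoid a higher-dimensional graphical decomposition by running mean curvature flow for a short time. Small total curvature gives a small $t^{-1}$ bound for $|A|^2$, the geometry is read off at a positive time, and the result is carried back to time zero. They obtain volume estimates in this way. We use the same idea to construct the minimizer.

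\begin{proposition}[see Proposition~\ref{prop:compactness}]\label{prop:intro}
Let $\x_j:M_j\to\overline B_1$ be smooth immersions of closed connected manifolds with bounded volumes. Suppose that the curvature measures $(\x_j)_*(|A|^n\mu)$ converge to a measure $\sigma$ with $\sigma(B_r(y))\leq Kr^{n\alpha}$ for all balls, where $0<\alpha<1$. Then infinitely many $M_j$ are diffeomorphic to one manifold $M$, and $M$ has an immersion $\x$ of class $C^{1,\alpha}\cap W^{2,n}$ with $\W(\x)\leq\liminf_j\W(\x_j)$.
\end{proposition}

The decay is assumed only for the limit measure, so the $\x_j$ need not be graphical at any fixed scale. Nevertheless, their flows exist for a uniform time and subconverge at positive times. Applying the smoothing estimate at the scale $r=\sqrt t$ shows that the limit flow satisfies
\[
|A|^2+|\nabla A|\leq Ct^{\alpha/4-1}.
\]
This is integrable at $t=0$, so the flow has a $C^1$ initial value. The energy of that initial value is controlled because $\W$ grows at most by a factor $e^{Ct}$ along the flows.

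The second difficulty is to prove the decay of $\sigma$, since $\W$ sees only $\Ao$. We count the local minima of height functions against their critical points of index one. This bounds $\int|A|^n$ by $\W$, with no additive constant when the submanifold has planar ends. M\"obius invariance then bounds the volume ratios. Next, in every sufficiently wide annulus with small total curvature, we find a sphere that cuts all sheets along nearly equatorial $(n-1)$-spheres. Since $S^{n-1}$ is simply connected, there is no branching. Cutting along this sphere and comparing energies gives a hole-filling inequality, which excludes atoms of $\sigma$ and yields the decay at the same time.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec2} recalls standard facts and derives the bounds on total curvature and volume. Section~\ref{sec3} contains the flow estimates and the proof of Proposition~\ref{prop:intro}. Section~\ref{sec4} constructs the slices and the comparison immersions. Theorems~\ref{thm:prime} and~\ref{thm:sum} are proved in Section~\ref{sec5}.

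\medskip
\noindent\textbf{Notation and conventions.}
\begin{itemize}
\item The integers $n\geq3$ and $m\geq1$ are fixed. Positive constants $c,C$ depend only on them unless we say otherwise.
\item $B_r(y)$ is an open ball of $\R^{n+m}$, $B_r=B_r(0)$, and $A_{s,r}(y)=B_r(y)\setminus\overline B_s(y)$.
\item $\omega_n$ and $|S^k|$ are the volumes of the unit $n$-ball and the unit $k$-sphere.
\item An immersion $\x$ has metric $g$, volume measure $\mu$ and mean curvature vector $\mathbf H=\tr_gA$, so that $\Ao=A-\frac1n g\otimes\mathbf H$.
\item Linear subspaces are identified with their orthogonal projections, and $T_q$ is the tangent plane $d\x(T_qM)$.
\item $\E(\x):=\int_M|A|^n\,d\mu$ is the total curvature.
\item For $U\subset\R^{n+m}$, we write $\mu(\x;U)$, $\E(\x;U)$ and $\W(\x;U)$ for the volume and the two energies of $\x^{-1}(U)$.
\item Along a flow, $\x_t=\x(\cdot,t)$ and $\square=\partial_t-\Delta$.
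\end{itemize}

\section{Preliminaries}\label{sec2}

\subsection{Weak immersions and connected sums}

A \emph{weak immersion} is a $C^1$ immersion of class $W^{2,n}_{\mathrm{loc}}$. It has \emph{$k$ planar ends} if the complement of some compact subset of $M$ has $k$ components, each mapped by a smooth diffeomorphism onto the exterior of a ball in an affine $n$-plane. The case $k=0$ means that $M$ is closed. By mollification on a compact set, such a map is a limit in $C^1\cap W^{2,n}$ of smooth immersions with $k$ planar ends, and $\E$ and $\W$ converge. In particular, $\beta(M)$ is also the infimum of $\W$ over weak immersions.

Connected sums are formed along smoothly embedded discs, with any choice of orientations. By the disc theorem \cite{Pal60}, given summands have only finitely many connected sums up to diffeomorphism, and summands diffeomorphic to $S^n$ may be omitted. A manifold with a nonseparating sphere has either $S^1\times S^{n-1}$ or the nonorientable $S^{n-1}$-bundle over $S^1$ as a summand. If a manifold has no nonseparating sphere, then neither do its summands.

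The next lemma is proved by the construction familiar from surfaces \cite{Sim93}.

\begin{lemma}\label{lem:subadditive}
Every connected sum satisfies $\beta(M_1\#M_2)\leq\beta(M_1)+\beta(M_2)$.
\end{lemma}

\begin{proof}
Let $\x_i:M_i\to\R^{n+m}$ be smooth immersions and let $p_i\in M_i$. Near $p_i$, write $\x_i$ as the graph of a function $u$ with $u(0)=0$ and $Du(0)=0$. Cutting $u$ off at scale $s$ keeps its second derivatives bounded and changes $\W$ by $O(s^n)$. We may therefore assume that $\x_i$ is flat near $p_i$. The image of $\x_2$ is a null set, so after a small perturbation which is a translation near $p_2$, the point $\x_2(p_2)$ has only one preimage.

An inversion centered at this point turns $M_2\setminus\{p_2\}$ into an immersed manifold with one planar end and the same energy. Scale it down and insert it in the flat part of $\x_1$. The result has energy $\W(\x_1)+\W(\x_2)$. Reflecting the inserted part gives the other choice of orientation.
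\end{proof}

\subsection{Standard estimates}

Let $\x$ be a smooth immersion of a closed manifold. The Michael--Simon inequality \cite{MS73} and H\"older's inequality give a constant $\delta_1=\delta_1(n,m)>0$ with the following property. If $\E(\x;B_r(y))\leq\delta_1^n$, then
\begin{equation}\label{eq:sobolev}
\|v\|_{L^{2n/(n-2)}}\leq C\|\nabla v\|_{L^2}
\end{equation}
for Lipschitz functions $v$ supported in $\x^{-1}(B_r(y))$, and
\begin{equation}\label{eq:lower-volume}
\mu(\x;B_r(y))\geq cr^n\quad\text{if }\x(M)\cap B_{r/2}(y)\neq\emptyset .
\end{equation}
Without any smallness assumption, for a Lipschitz function $h\geq0$ on $M$ and $y=\x(q)$, the monotonicity formula \cite[\S18]{Sim83} gives
\begin{equation}\label{eq:monotonicity}
\omega_nh(q)\leq R^{-n}\int_{\x^{-1}(B_R(y))}h\,d\mu
+\int_0^Rs^{-n}\int_{\x^{-1}(B_s(y))}\bigl(|\nabla h|+h|\mathbf H|\bigr)\,d\mu\,ds .
\end{equation}

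We use the following facts about the mean curvature flow $\partial_t\x=\mathbf H$ of a closed manifold; see \cite{AB10}. The flow continues as long as $|A|$ stays bounded. It satisfies
\begin{equation}\label{eq:evolution}
\partial_tg=-2\langle\mathbf H,A\rangle,\qquad \nabla_tA=\Delta A+Q(A),
\end{equation}
where $\nabla_t$ is compatible with the metrics of the tangent and normal bundles, and $Q$ is an $O(n)\times O(m)$-equivariant homogeneous cubic polynomial. If $|A|\leq L$ on $[t-s,t]$ and $L^2s\leq1$, then
\begin{equation}\label{eq:bernstein}
|\nabla^kA|(\cdot,t)\leq C_kLs^{-k/2},\qquad k\geq1 .
\end{equation}

\begin{lemma}[\cite{Lan85,Bre15}]\label{lem:langer}
Let $\x_j:M_j\to\overline B_1$ be smooth immersions of closed connected $n$-manifolds. Suppose that their volumes are bounded and that $\sup_j\sup_{M_j}|\nabla^kA|<\infty$ for each $k\geq0$. Then, along a subsequence, there are a closed manifold $M$ and diffeomorphisms $\phi_j:M\to M_j$ such that $\x_j\circ\phi_j$ converges smoothly to an immersion.
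\end{lemma}

\subsection{Total curvature and volume ratios}

Set
\[
\kappa_n:=n^{n/2}(n-1)^{1-n/2},\qquad \tau_n:=\kappa_n|S^n| .
\]
The next proof uses the height functions of Chern--Lashof \cite{CL57}. The observation that $\Ao$ controls their saddle points goes back to \cite{Pin86,SX00}. Morse inequalities for immersions with planar ends also appear in \cite{Zha26}.

\begin{lemma}\label{lem:morse}
Let $\x$ be a weak immersion of a connected manifold with $k$ planar ends.
\begin{enumerate}[label=(\alph*)]
\item If $k=0$, then $\E(\x)\leq C(1+\W(\x))$.
\item If $k\geq1$, then $\E(\x)\leq C\W(\x)$ and $\W(\x)\geq(k-1)\tau_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\x$ is smooth. For almost every unit vector $v$, the function $h_v=\langle\x,v\rangle$ is Morse and is nonconstant on each end. Let $c_i(v)$ be the number of its critical points of index $i$, and let $\bar c_i$ be the average of $c_i$ over $S^{n+m-1}$. The Hessian at a critical point is $A_v=\langle A,v\rangle$. The area formula on the unit normal bundle gives
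\begin{equation}\label{eq:chern-lashof}
|S^{n+m-1}|\,\bar c_i=\int_M\int_{\{v\in T_q^\perp:\ |v|=1,\ \operatorname{ind}A_v=i\}}|\det A_v|\,dv\,d\mu(q).
\end{equation}

The metric is complete and $|\nabla h_v|$ is a positive constant on each end, so Morse theory applies. For large $a$, the set $\{h_v\leq-a\}$ consists of $k$ disjoint half-spaces, and $\{h_v\leq a\}$ is connected. A critical point of index $0$ adds one component to the sublevel set. One of index $1$ removes at most one component, and the others do not change the number. Hence
\begin{equation}\label{eq:morse}
\bar c_0+k-1\leq\bar c_1 .
\end{equation}

Let $B$ be a symmetric matrix with eigenvalues $-a<0<b_1,\dots,b_{n-1}$, and let $b$ be the mean of the $b_i$. Then $|\mathring B|^2\geq\frac{n-1}{n}(a+b)^2$, and therefore
\[
|\det B|\leq ab^{n-1}\leq\frac{(n-1)^{n-1}}{n^n}(a+b)^n\leq\kappa_n^{-1}|\mathring B|^n .
\]
The function $v\mapsto|\Ao_v|^2$ is a nonnegative quadratic form on $T_q^\perp$ with trace $|\Ao|^2$. Diagonalizing it and using the convexity of $s\mapsto s^{n/2}$, we obtain
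\[
\int_{S^{m-1}}|\Ao_v|^n\,dv\leq|\Ao|^n\int_{S^{m-1}}|v_1|^n\,dv=\frac{2|S^{n+m-1}|}{|S^n|}\,|\Ao|^n .
\]
Since $n\geq3$, nondegenerate forms $A_v$ and $A_{-v}$ cannot both have index $1$. Thus \eqref{eq:chern-lashof} yields
\begin{equation}\label{eq:c1}
\bar c_1\leq\W(\x)/\tau_n .
\end{equation}

Finally, the expression $|\Ao|^n+\int_{\{A_v>0\}}\det A_v\,dv$ is continuous and homogeneous of degree $n$ in $A$, and it is positive for $A\neq0$. It is therefore at least $c|A|^n$, so $\E(\x)\leq C(\W(\x)+\bar c_0)$. Both assertions now follow from \eqref{eq:morse} and \eqref{eq:c1}.
\end{proof}

As in the work of Li--Yau \cite{LY82}, a conformally invariant bound controls all volume ratios.

\begin{corollary}\label{cor:volume}
If $\x$ is a smooth immersion of a closed connected manifold, then
\[
\mu(\x;B_r(y))\leq C(1+\W(\x))\,r^n,\qquad\forall\,y\in\R^{n+m},\quad\forall\,r>0 .
\]
\end{corollary}

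\begin{proof}
Assume that $y=0$ and $r=1$. Let $\tilde\x$ be the composition of $\x$ with the inverse stereographic projection into $S^{n+m}\subset\R^{n+m+1}$. Then $\W(\tilde\x)=\W(\x)$, and the Euclidean second fundamental form of $\tilde\x$ has norm at least $1$. By Lemma~\ref{lem:morse}(a), the volume of $\tilde\x$ is at most $C(1+\W(\x))$. The conformal factor $2/(1+|\x|^2)$ is at least $1$ on $\x^{-1}(B_1)$, which proves the claim.
\end{proof}

\section{A priori estimates for mean curvature flow}\label{sec3}

\subsection{Smoothing under small total curvature}

Parts (a) and (b) below are a weaker form, for closed flows, of the local estimates in \cite[Sections 3--4]{HW26}. In the closed case there is a short proof by a covering argument of the kind used in \cite{KS02}. We include it because it also gives part (c).

\begin{proposition}\label{prop:smoothing}
There exists $\delta_0=\delta_0(n,m)>0$ with the following property. Let $\x_0$ be a smooth immersion of a closed manifold, and suppose that for some $r>0$ and $\delta\in(0,\delta_0]$,
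\[
\E(\x_0;B_r(y))\leq\delta^n,\qquad\forall\,y\in\R^{n+m}.
\]
Then the mean curvature flow starting from $\x_0$ exists on $[0,r^2]$, and for $0<t\leq r^2$:
\begin{enumerate}[label=(\alph*)]
\item $\E(\x_t;B_r(y))\leq C\delta^n$ for all $y$;
\item $|\nabla^kA|\leq C_k\,\delta^{1/2}\,t^{-(k+1)/2}$ for all $k\geq0$;
\item $\W(\x_t)\leq e^{Ct/r^2}\,\W(\x_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling, take $r=1$. Let $I$ be the intersection of $[0,1]$ with the maximal interval of existence.

\smallskip
\noindent\textbf{Step 1. Integral estimates.}
By equivariance, the trace-free part of $Q(A)$ vanishes when $\Ao=0$. Its norm is therefore at most $C|A|^2|\Ao|$. Taking the trace-free part commutes with $\nabla_t$ and $\Delta$, so both $B=A$ and $B=\Ao$ satisfy
\[
\square|B|^2\leq-2|\nabla B|^2+C|A|^2|B|^2 .
\]
Put $u=|B|^{n/2}$. Then $u^2$ is of class $C^2$, and $\square u^2\leq-\frac4n|\nabla u|^2+C|A|^2u^2$.

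Fix $\varphi\in C_c^\infty(B_1)$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $B_{1/2}$, and let $\varphi_y=\varphi(\x-y)$. Since $\square\x=0$, we have $|\nabla\varphi_y|+|\square\varphi_y^2|\leq C$. The volume element is nonincreasing, so Young's inequality gives
\[
\frac{d}{dt}\int\varphi_y^2u^2\,d\mu\leq-\frac1n\int|\nabla(\varphi_yu)|^2\,d\mu+C\int|A|^2\varphi_y^2u^2\,d\mu+C\int_{\x_t^{-1}(B_1(y))}u^2\,d\mu .
\]
By H\"older's inequality and \eqref{eq:sobolev}, the first term on the right absorbs the second if $\E(\x_t;B_1(y))\leq\delta_2^n$, for a suitable $\delta_2=\delta_2(n,m)\leq\delta_1$. In that case,
\begin{equation}\label{eq:local-growth}
\frac{d}{dt}\int\varphi_y^2|B|^n\,d\mu\leq C\int_{\x_t^{-1}(B_1(y))}|B|^n\,d\mu .
\end{equation}

The function $F(t)=\sup_y\int\varphi_y^2|A|^n\,d\mu$ is continuous, and $F(0)\leq\delta^n$. Covering a unit ball by balls of radius $1/2$ gives $\sup_y\E(\x_t;B_1(y))\leq C_0F(t)$. As long as $C_0F\leq\delta_2^n$, \eqref{eq:local-growth} and Gr\"onwall's inequality imply $F(t)\leq e^{Ct}\delta^n$. If $\delta_0$ is small, this condition persists on all of $I$, and (a) holds on $I$. Integrating \eqref{eq:local-growth} over $y\in\R^{n+m}$ with $B=\Ao$ gives $\frac{d}{dt}\W(\x_t)\leq C\W(\x_t)$. This proves (c) on $I$.

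\smallskip
\noindent\textbf{Step 2. Pointwise estimates.}
Let $t\in I$ be positive, and suppose that $s|A|^2(\cdot,s)\leq1$ for all $s\leq t$. This is true for small $t$. By \eqref{eq:bernstein}, $|\nabla A|\leq C/t$ at time $t$. Fix $p\in M$ and put $a=\sqrt t\,|A|(p,t)\leq1$. Then $|A|\geq a/(2\sqrt t)$ on the intrinsic ball of radius $ca\sqrt t$ about $p$. Since $|A|\leq t^{-1/2}$, this ball has volume at least $c(a\sqrt t)^n$. Part (a) now gives $a^{2n}\leq C\delta^n$, that is,
\[
\sqrt t\,|A|(\cdot,t)\leq C\delta^{1/2}.
\]
For small $\delta_0$ the right-hand side is at most $1/2$. By continuity, the estimate holds for all positive $t\in I$. Hence $I=[0,1]$, and (b) follows from \eqref{eq:bernstein}.
\end{proof}

\subsection{Compactness under decay of the limit curvature measure}

\begin{proposition}\label{prop:compactness}
Let $\x_j:M_j\to\overline B_1$ be smooth immersions of closed connected manifolds with bounded volumes and $\W(\x_j)\to b$. Suppose that the measures $\sigma_j:=\E(\x_j;\cdot)$ converge weakly to $\sigma$, and that for some $K>0$ and $\alpha\in(0,1)$,
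\begin{equation}\label{eq:decay}
\sigma(B_r(y))\leq Kr^{n\alpha},\qquad\forall\,y\in\R^{n+m},\quad\forall\,r>0 .
\end{equation}
Then, along a subsequence, all $M_j$ are diffeomorphic to one manifold $M$, and there is an immersion $\x\in C^{1,\alpha}\cap W^{2,n}(M;\R^{n+m})$ with $\W(\x)\leq b$. If $b=0$, then $M$ is diffeomorphic to $S^n$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $K$ and $\alpha$.

\smallskip
\noindent\textbf{Step 1. The limit flow.}
If $y_j\to y$, then $B_r(y_j)\subset\overline B_{3r/2}(y)$ for large $j$. Since all the measures are supported in $\overline B_1$, it follows that for every $r>0$ there is an index $j(r)$ with
\begin{equation}\label{eq:eventual}
\sup_y\sigma_j(B_r(y))\leq2K(2r)^{n\alpha},\qquad\forall\,j\geq j(r).
\end{equation}
Fix $r_1\leq1$ with $2K(2r_1)^{n\alpha}\leq\delta_0^n$, and set $t_1=r_1^2$. By Proposition~\ref{prop:smoothing}, for large $j$ the flow $\x_{j,t}$ starting from $\x_j$ exists on $[0,t_1]$, and all derivatives of its curvature are uniformly bounded away from $t=0$. It stays in $\overline B_1$ and its volume does not increase.

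Apply Lemma~\ref{lem:langer} at time $t_1$, and use the resulting diffeomorphisms to identify $M_j$ with $M$. Integrating the evolution equations of the metric and its connection backward from $t_1$ bounds all derivatives of $\x_{j,t}$ on compact subsets of $M\times(0,t_1]$. A subsequence therefore converges smoothly to a mean curvature flow $\x_t$, $0<t\leq t_1$. By Proposition~\ref{prop:smoothing}(c),
\begin{equation}\label{eq:limit-energy}
\W(\x_t)\leq e^{Ct}\,b .
\end{equation}
If $b=0$, then $\x_t$ is totally umbilic, and so $M$ is diffeomorphic to $S^n$.

\smallskip
\noindent\textbf{Step 2. Returning to the initial time.}
By \eqref{eq:eventual}, for each $r\leq r_1$ and all large $j$, Proposition~\ref{prop:smoothing} applies to the same flows at scale $r$ with $\delta=Cr^\alpha$. Letting $j\to\infty$ in part (a) gives
\begin{equation}\label{eq:limit-decay}
\E(\x_t;B_r(y))\leq Cr^{n\alpha},\qquad 0<t\leq r^2\leq t_1 .
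\end{equation}
Part (b) with $r=\sqrt t$ gives $|A|\leq Ct^{\alpha/4-1/2}$ and $|\nabla A|\leq Ct^{\alpha/4-1}$. Consequently,
\[
|\partial_tg|_g\leq Ct^{\alpha/2-1},\qquad
|\partial_t\,d\x_t|_g=|d\mathbf H|_g\leq C\bigl(|\nabla A|+|A|^2\bigr)\leq Ct^{\alpha/4-1}.
\]
These bounds and the bound for $|\mathbf H|$ are integrable at $t=0$. Thus the metrics $g(t)$ are uniformly equivalent, and $\x_t$ converges in $C^1$ to an immersion $\x$ as $t\to0$.

\smallskip
\noindent\textbf{Step 3. Regularity and energy of the limit.}
By the $C^1$ convergence, near any $p\in M$ the maps $\x$ and $\x_t$, for small $t$, are graphs of functions $u$ and $u_t$ over a fixed ball in $T_p$, with $|Du_t|\leq1$ and $u_t\to u$ in $C^1$. Since $|D^2u_t|\leq C|A|$, \eqref{eq:limit-decay} shows that $u_t\rightharpoonup u$ in $W^{2,n}$, and that the integral of $|D^2u|^n$ over any small ball of radius $r$ is at most $Cr^{n\alpha}$. Morrey's Dirichlet growth theorem gives $u\in C^{1,\alpha}_{\mathrm{loc}}$.

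In these coordinates the integrand of $\W$ has the form $|L(Du)D^2u|^n$, where $L(Du)$ is a linear map depending continuously on $Du$. Weak lower semicontinuity of the $L^n$ norm, a partition of unity on $M$, and \eqref{eq:limit-energy} give
\[
\W(\x)\leq\liminf_{t\to0}\W(\x_t)\leq b .
\]

It remains to choose the parametrization. The graph charts form an atlas on $M$ which is $C^1$-compatible with the smooth one and has transition maps of class $C^{1,\alpha}\cap W^{2,n}$. Locally, this class of diffeomorphisms is closed under composition and inversion. Embed $M$ smoothly in a Euclidean space. Approximate the embedding in $C^1$ by a map of class $C^{1,\alpha}\cap W^{2,n}$ in the graph charts, and compose with the nearest point projection onto $M$. This gives a $C^1$ diffeomorphism $\psi$ of $M$ which is of class $C^{1,\alpha}\cap W^{2,n}$ from the graph charts to the smooth charts. Then $\x\circ\psi^{-1}$ is the required immersion.
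\end{proof}

\section{Flat slices and comparison immersions}\label{sec4}

Throughout this section, $\x:M\to\R^{n+m}$ is a smooth immersion of a closed connected manifold. We first find a sphere that meets every sheet of $\x$ in a controlled way. We then cut $M$ along this sphere and estimate the cost of closing the pieces.

\subsection{Existence of flat slices}

\begin{definition}\label{def:flat}
Let $0<\gamma<1$. The \emph{slice} $\Sigma=\x^{-1}(\partial B_\rho(y))$ is \emph{$\gamma$-flat} if every component $\Gamma$ of $\Sigma$ satisfies
\begin{equation}\label{eq:flat}
\sup_{q\in\Gamma}|T_q^\perp(\x(q)-y)|\leq\gamma\rho,\qquad
\sup_{q,q'\in\Gamma}|T_q-T_{q'}|\leq\gamma,\qquad
\rho\int_\Gamma|A|^n\leq\gamma^n .
\end{equation}
\end{definition}

The first condition makes $\x$ transverse to the sphere. Thus $\Sigma$ is a closed hypersurface of $M$, possibly empty, and the integral refers to its $(n-1)$-dimensional measure. In the next proof we apply the monotonicity formula to functions of the tangent plane, a device due to Hutchinson \cite{Hut86}.

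\begin{lemma}\label{lem:slice}
For $\Lambda>0$ and $\gamma\in(0,1)$, there exist $\theta\in(0,1)$, $\epsilon_0>0$ and $C_1$, depending only on $n,m,\Lambda,\gamma$, with the following property. If $\W(\x)\leq\Lambda$ and
\[
e:=\E(\x;A_{\theta r,r}(y))\leq\epsilon_0,
\]
then there is $\rho\in(\theta r,r)$ such that $\Sigma=\x^{-1}(\partial B_\rho(y))$ is $\gamma$-flat and $\rho\int_\Sigma|A|^n\leq C_1e$.
\end{lemma}

\begin{proof}
Take $y=0$ and $r=1$. Constants in this proof may depend on $\Lambda$ and $\gamma$, but not on $\theta$ or $\epsilon_0$. By Lemma~\ref{lem:morse} and Corollary~\ref{cor:volume}, $\E(\x)\leq C$, and $\mu(\x;B_s(z))\leq\nu s^n$ for all balls, where $\nu=\nu(n,m,\Lambda)$. Fix an integer $J>2^{n+1}\nu/\omega_n$, and set
\[
a_i=(\gamma/4)^i\quad(1\leq i\leq J),\qquad\lambda=\frac{\gamma a_J}{4J}.
\]
We require $\theta<a_J/2$.

\smallskip
\noindent\textbf{Step 1. Choosing $J$ radii.}
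Push the measure $|A|^n\mu$ on $\x^{-1}(A_{\theta,1})$ forward to $\R$ by $|\x|$. The weak type maximal inequality and Sard's theorem give, for each $i$, a regular value $\rho_i\in[a_i,2a_i]$ of $|\x|$ such that
\begin{equation}\label{eq:maximal}
\E\bigl(\x;\{z\in A_{\theta,1}:\ \bigl||z|-\rho_i\bigr|<s\}\bigr)\leq Ces,\qquad\forall\,s>0 .
\end{equation}
Let $\Sigma_i=\x^{-1}(\partial B_{\rho_i})$. Letting $s\to0$ and using the coarea formula gives
\begin{equation}\label{eq:slice-energy}
\rho_i\int_{\Sigma_i}|A|^n\leq Ce .
\end{equation}

Let $q\in\Sigma_i$ and $s\leq1/2$, so that $B_s(\x(q))\subset B_1$. By H\"older's inequality and \eqref{eq:maximal}, the integral of $|A|$ over the preimage of $B_s(\x(q))\cap A_{\theta,1}$ is at most $C(es)^{1/n}s^{n-1}$. The preimage of $\overline B_\theta$ contributes at most $C\theta^{n-1}$, and contributes nothing unless $s\geq a_J/2$. Hence
\begin{equation}\label{eq:dini}
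\int_0^{1/2}s^{-n}\int_{\x^{-1}(B_s(\x(q)))}|A|\,d\mu\,ds\leq C\bigl(e^{1/n}+\theta^{n-1}\bigr).
\end{equation}

\smallskip
\noindent\textbf{Step 2. Counting tangent planes.}
The pair $\Pi(q)=(T_q,T_q^\perp\x(q))$ records the affine tangent plane at $q$. Since $T^\perp d\x=0$, we have $|\nabla\Pi|\leq C|A|$ on $\x^{-1}(B_1)$. For $q\in\Sigma_i$, apply \eqref{eq:monotonicity} with $R=1/2$ and
\[
h=\bigl(1-\lambda^{-1}|\Pi-\Pi(q)|\bigr)_+ .
\]
By \eqref{eq:dini}, we can fix $\theta$ and $\epsilon_0$ so small that the last term of \eqref{eq:monotonicity} is at most $\omega_n/2$. Then
\[
\mu\bigl(\x^{-1}(B_1)\cap\{|\Pi-\Pi(q)|<\lambda\}\bigr)\geq2^{-n-1}\omega_n>\nu/J .
\]
Since $\mu(\x;B_1)\leq\nu$, we conclude that
\begin{equation}\label{eq:count}
\Pi(\Sigma_1\cup\dots\cup\Sigma_J)\text{ contains no $J$ points with mutual distances at least }2\lambda .
\end{equation}

\smallskip
\noindent\textbf{Step 3. Selecting the slice.}
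Suppose that every $\Sigma_i$ contains a point $q_i$ with $d_i:=|T_{q_i}^\perp\x(q_i)|>\gamma\rho_i$. Then $\gamma a_i<d_i\leq2a_i$. For $i<l$ it follows that
\[
|\Pi(q_i)-\Pi(q_l)|\geq d_i-d_l>\gamma a_i-2a_{i+1}=\gamma a_i/2\geq2\lambda,
\]
contrary to \eqref{eq:count}. So some $\Sigma_i$ satisfies the first condition in \eqref{eq:flat}.

Let $\Gamma$ be a component of this slice. If the connected set $\Pi(\Gamma)$ had diameter greater than $2J\lambda$, it would contain points at distances $0,2\lambda,\dots,2(J-1)\lambda$ from one of its points. This again contradicts \eqref{eq:count}. Since $2J\lambda\leq\gamma$, the second condition holds. The third follows from \eqref{eq:slice-energy} after decreasing $\epsilon_0$.
\end{proof}

\subsection{Caps and planar ends}

Let $\Sigma=\x^{-1}(\partial B_\rho(y))$ be a nonempty $\gamma$-flat slice. We call the closures of the components of $M\setminus\Sigma$ \emph{pieces}. A piece is \emph{inner} if it is mapped into $\overline B_\rho(y)$, and \emph{outer} otherwise. Each component of $\Sigma$ borders one piece of each kind. For a piece $\Omega$, put
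\[
e(\Omega):=\rho\int_{\partial\Omega}|A|^n .
\]

\begin{lemma}\label{lem:surgery}
There exists $\gamma_0=\gamma_0(n,m)>0$ such that, if $\gamma\leq\gamma_0$, every component of $\Sigma$ is diffeomorphic to $S^{n-1}$, and each piece $\Omega$ can be closed up by discs to a smooth manifold $\widehat\Omega$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If every component of $\Sigma$ separates $M$, then $M$ is a connected sum of the manifolds $\widehat\Omega$.
\item Every piece satisfies $\beta(\widehat\Omega)\leq\W(\x|_\Omega)+Ce(\Omega)$.
\item Every inner piece satisfies $\E(\x|_\Omega)\leq C\bigl(\W(\x|_\Omega)+e(\Omega)\bigr)$.
\item If some component of $\Sigma$ does not separate $M$, then $\W(\x)\geq2\tau_n-C\gamma^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y=0$ and $\rho=1$. Let $\Gamma$ be a component of $\Sigma$, let $P$ be the tangent plane $T_q$ at one of its points, and put $a=\|A\|_{L^n(\Gamma)}\leq\gamma$. Steps 1 and 2 use only \eqref{eq:flat} and the immersion near $\Gamma$.

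\smallskip
\noindent\textbf{Step 1. Graphical representation near $\Gamma$.}
We use the coordinates
\[
\Psi(z,w)=\sqrt{1-|w|^2}\,z+w,\qquad z\in P,\quad w\in P^\perp,\quad|w|<1 .
\]
In these coordinates the unit ball is $\{|z|<1\}$, and the sets $\{w=\mathrm{const}\}$ are affine planes. Write $\x=\Psi(z,w)$ near $\Gamma$. By \eqref{eq:flat}, along $\Gamma$ we have
\[
|w|\leq2\gamma,\qquad|dw|\leq C|T-P|\leq C\gamma,\qquad|dz-d\x|\leq C\gamma .
\]
For small $\gamma$, the map $z$ is therefore a local diffeomorphism near $\Gamma$, and it maps $\Gamma$ to the unit sphere $S\subset P$ as a covering. Since $n\geq3$, this covering is a diffeomorphism. Thus $z$ is a chart on a neighborhood of $\Gamma$, and $\x=\Psi(z,w(z))$ for a smooth function $w$ defined near $S$.

Consider any graph $X(z)=\Psi(z,w(z))$, at a point where $|z|\leq2$ and $|w|+|Dw|$ is small. Differentiating twice gives $|D^2X-D^2w|\leq C(|w||D^2w|+|Dw|)$. The normal space is close to $P^\perp$, so
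\begin{equation}\label{eq:graph}
|A|\leq C\bigl(|D^2w|+|Dw|\bigr),\qquad|D^2w|\leq C\bigl(|A|+|Dw|\bigr).
\end{equation}
Since $|\nabla T|\leq C|A|$ and $n>\dim S$, Morrey's inequality on $S$ gives $\sup_\Gamma|T-P|\leq Ca$. If $w_0$ is the value of $w$ at a point of $S$, we obtain
\begin{equation}\label{eq:cauchy-data}
\|w-w_0\|_{W^{2,n}(S)}+\|\partial_rw\|_{W^{1,n}(S)}\leq Ca .
\end{equation}

\smallskip
\noindent\textbf{Step 2. Extension.}
Let $p=n+1$. Since $1-\frac{n-1}{n}>1-\frac1p-\frac{n-1}{p}$, the Sobolev embedding on $S$ gives
\[
W^{2,n}(S)\times W^{1,n}(S)\subset W^{2-1/p,p}(S)\times W^{1-1/p,p}(S).
\]
The space on the right is the trace space of $W^{2,p}$ on the unit ball of $P$. By \eqref{eq:cauchy-data} and the trace and extension theorems, there is a function $\tilde w:P\to P^\perp$ which agrees with $w$ to first order on $S$, equals $w_0$ for $|z|\geq2$, and satisfies
\[
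\|\tilde w-w_0\|_{C^1}\leq C\|\tilde w-w_0\|_{W^{2,p}}\leq Ca .
\]
We call the restrictions of $\Psi(z,\tilde w(z))$ to $\{|z|\leq1\}$ and to $\{|z|\geq1\}$ the \emph{cap} and the \emph{end} of $\Gamma$. By \eqref{eq:graph}, each has total curvature at most $Ca^n$.

\smallskip
\noindent\textbf{Step 3. Closing the pieces.}
Define $\widehat\Omega$ by attaching a disc to each component $\Gamma$ of $\partial\Omega$ by means of $z:\Gamma\to S$. The same parametrization is used on the two sides of $\Gamma$. Form the graph whose vertices are the pieces and whose edges are the components of $\Sigma$. If all components separate, this graph is a tree, and (a) follows.

Attaching the caps to an outer piece $\Omega$ gives a weak immersion of $\widehat\Omega$ with energy at most $\W(\x|_\Omega)+Ce(\Omega)$. Attaching the ends to an inner piece with $k\geq1$ boundary components gives a weak immersion with $k$ planar ends and the same energy bound. Invert it about a point outside its image. Each end becomes a punctured piece of a round sphere, and filling in the punctures gives a weak immersion of $\widehat\Omega$ with unchanged energy. This proves (b).

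Lemma~\ref{lem:morse}(b), applied before the inversion, gives (c). It also shows that an inner piece with $k\geq2$ satisfies
\begin{equation}\label{eq:two-ends}
\W(\x|_\Omega)\geq(k-1)\tau_n-Ck\gamma^n\geq\tau_n-2C\gamma^n,
\end{equation}
provided that $C\gamma_0^n\leq\tau_n$.

\smallskip
\noindent\textbf{Step 4. Nonseparating components.}
The inversion in $\partial B_1$ fixes $\x|_\Sigma$ and maps the outer pieces into $\overline B_1$. Its differential at $\x(q)$, $q\in\Sigma$, is the reflection along $\x(q)$. It preserves $|T_q^\perp\x(q)|$, and it changes $T_q$ and $|A|(q)$ by at most $C|T_q^\perp\x(q)|\leq C\gamma$. Each $\Gamma$ has bounded volume by Step 1. Hence the inverted immersion satisfies \eqref{eq:flat} with $C\gamma$ in place of $\gamma$. After decreasing $\gamma_0$ and enlarging $C$, we see that \eqref{eq:two-ends} holds for outer pieces too.

If some component of $\Sigma$ does not separate, the graph of Step 3 contains a cycle. This cycle passes through an inner and an outer piece, each with at least two boundary components. Adding \eqref{eq:two-ends} for these two pieces proves (d).
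\end{proof}

\section{Existence of minimizers}\label{sec5}

\subsection{Compactness of almost minimizing sequences}

Both main theorems will follow from the next result.

\begin{theorem}\label{thm:almost}
Let $\x_j:M_j\to\R^{n+m}$ be smooth immersions of closed connected manifolds with $\W(\x_j)\to b<\infty$. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item Either $b<2\tau_n$, or no $M_j$ contains a nonseparating sphere.
\item There exist $\eta>0$ and $\varepsilon_j\to0$ such that, whenever $M_j$ is a connected sum of manifolds $Y_1,\dots,Y_k$ with $\sum_i\beta(Y_i)\leq b+\eta$, we have
\[
\max_i\beta(Y_i)\geq\W(\x_j)-\varepsilon_j .
\]
\end{enumerate}
Then the conclusions of Proposition~\ref{prop:compactness} hold for some $\alpha\in(0,1)$.
\end{theorem}

\begin{proof}
Constants in this proof may depend on $b$ and $\eta$. We may assume that $\W(\x_j)\leq b+1$. By Lemma~\ref{lem:morse} and Corollary~\ref{cor:volume}, the total curvatures and volume ratios of all M\"obius images of the $\x_j$ in $\R^{n+m}$ are uniformly bounded.

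\smallskip
\noindent\textbf{Step 1. M\"obius normalization.}
We arrange that $\x_j(M_j)\subset\overline B_1$, that no ball of a fixed radius $r_0>0$ contains $\x_j(M_j)$, and, if $b>0$, that
\begin{equation}\label{eq:balanced}
\W(\x_j;B_{r_0}(y))\leq\tfrac12\W(\x_j),\qquad\forall\,y\in\R^{n+m}.
\end{equation}
If $b=0$, it suffices to make the image have diameter one and pass through the origin.

Let $b>0$. The measure $\W(\x_j;\cdot)$ has no atoms. Among the closed balls carrying at least half of its mass, there is therefore one of least radius, and this radius is positive. After a similarity, this ball is $\overline B_1$. A subset of $\R^{n+m}\cup\{\infty\}$ with sufficiently small chordal diameter either misses $\overline B_1$ or lies in a ball of radius $1/2$. In both cases it carries at most half of the mass.

For an integer $L$, place $L^{n+m}$ disjoint balls of radius $1/L$ in $[-1,1]^{n+m}$. At most $C$ of them carry total curvature greater than $\delta_1^n$. By \eqref{eq:lower-volume} and the volume bound, at most $CL^n$ of the others have a concentric ball of half the radius that meets $\x_j(M_j)$. Hence, for a fixed large $L$, the image misses a ball $B_{1/(2L)}(y_j)$ with $y_j\in[-1,1]^{n+m}$. Compose $\x_j$ with
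\[
y\longmapsto\frac{y-y_j}{2L\,|y-y_j|^2}.
\]
The new image lies in $\overline B_1$. These maps are uniformly bi-Lipschitz for the chordal metric, so \eqref{eq:balanced} holds for some $r_0>0$. In particular, no ball of radius $r_0$ contains the image.

In both cases the volumes are now bounded. Passing to a subsequence, we assume that $\sigma_j=\E(\x_j;\cdot)$ converges weakly to a finite measure $\sigma$.

\smallskip
\noindent\textbf{Step 2. The comparison inequality.}
Fix $\gamma\leq\gamma_0$. If $b<2\tau_n$, take $\gamma$ so small that the lower bound in Lemma~\ref{lem:surgery}(d) exceeds $b$. By (i), for large $j$ every component of every $\gamma$-flat slice of $\x_j$ separates $M_j$. Let $\theta$ and $\epsilon_0$ be given by Lemma~\ref{lem:slice} with $\Lambda=b+1$. We may assume that $\varepsilon_j\geq0$, and if $b=0$ we replace $\varepsilon_j$ by $\W(\x_j)$.

We claim that, after decreasing $\epsilon_0$, for all large $j$, all $y$ and all $r\leq r_0$,
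\begin{equation}\label{eq:comparison}
e:=\sigma_j(A_{\theta r,r}(y))\leq\epsilon_0
\quad\Longrightarrow\quad
\sigma_j(B_{\theta r}(y))\leq C(e+\varepsilon_j).
\end{equation}

Take the $\gamma$-flat slice of radius $\rho\in(\theta r,r)$ provided by Lemma~\ref{lem:slice}. If it is empty, then the connected set $\x_j(M_j)$ misses $B_\rho(y)$ by Step 1, and there is nothing to prove. Otherwise, let $\Omega_1,\dots,\Omega_k$ be the pieces. They satisfy $\sum_ie(\Omega_i)\leq2C_1e$. By Lemma~\ref{lem:surgery}(c), it suffices to show that
\begin{equation}\label{eq:inner}
\sum_{\Omega_i\text{ inner}}\W(\x_j|_{\Omega_i})\leq\varepsilon_j+Ce .
\end{equation}

This is clear if $b=0$. Let $b>0$. By Lemma~\ref{lem:surgery}(a) and (b), $M_j$ is a connected sum of the $\widehat\Omega_i$, and
\[
\sum_i\beta(\widehat\Omega_i)\leq\W(\x_j)+Ce\leq b+\eta
\]
if $\epsilon_0$ is small and $j$ is large. By (ii), some piece, say $\Omega_1$, satisfies
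\[
\W(\x_j|_{\Omega_1})\geq\beta(\widehat\Omega_1)-Ce\geq\W(\x_j)-\varepsilon_j-Ce .
\]
For small $\epsilon_0$ and large $j$, the right-hand side exceeds $\frac12\W(\x_j)$. Thus $\Omega_1$ is an outer piece by \eqref{eq:balanced}. All the other pieces together have energy at most $\varepsilon_j+Ce$. This proves \eqref{eq:inner}, and hence \eqref{eq:comparison}.

\smallskip
\noindent\textbf{Step 3. Decay of the curvature measure.}
Letting $j\to\infty$ in \eqref{eq:comparison}, we find that
\begin{equation}\label{eq:hole}
\sigma(B_{\theta r}(y))\leq C_2\,\sigma\bigl(\overline B_r(y)\setminus B_{\theta r}(y)\bigr)
\end{equation}
whenever $r\leq r_0$ and the closed annulus on the right has measure less than $\epsilon_0$. For fixed $y$, this measure is at most $\sigma(\overline B_r(y)\setminus\{y\})$, which tends to zero with $r$. Hence $\sigma$ has no atoms. Since its support is compact, there is $r_2\in(0,r_0]$ such that $\sigma(\overline B_{r_2}(y))<\epsilon_0$ for all $y$.

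We now fill the hole, as in \cite{Wid71,Sim93}. Adding $C_2\sigma(B_{\theta r}(y))$ to both sides of \eqref{eq:hole} gives
\[
\sigma(B_{\theta r}(y))\leq\frac{C_2}{C_2+1}\,\sigma(B_{2r}(y)),\qquad\forall\,y\in\R^{n+m},\quad\forall\,r\leq r_2 .
\]
Iteration yields \eqref{eq:decay} for some $K$ and some $\alpha\in(0,1)$. Proposition~\ref{prop:compactness} now applies.
\end{proof}

\subsection{Prime manifolds}

Let $\M$ be a class of closed connected smooth $n$-manifolds which is invariant under diffeomorphisms, and put $\beta(\M)=\inf_{M\in\M}\beta(M)$. Call $\M$ \emph{prime} if $M_1\#M_2\in\M$ implies that $M_1\in\M$ or $M_2\in\M$.

\begin{theorem}\label{thm:class}
Let $\M$ be a prime class with $\beta(\M)<\infty$. Suppose that $\beta(\M)<2\tau_n$, or that no member of $\M$ contains a nonseparating sphere. Then some $M\in\M$ has an immersion $\x$ of class $C^{1,\alpha}\cap W^{2,n}$, $\alpha>0$, with $\W(\x)=\beta(\M)$.
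\end{theorem}

\begin{proof}
Choose $M_j\in\M$ and smooth immersions $\x_j$ of $M_j$ with $\W(\x_j)\to\beta(\M)$. If $M_j$ is a connected sum of $Y_1,\dots,Y_k$, then some $Y_i$ belongs to $\M$, by induction on $k$. So assumption (ii) of Theorem~\ref{thm:almost} holds with $\varepsilon_j=\W(\x_j)-\beta(\M)$. That theorem gives $M\in\M$ and $\x$ with $\W(\x)\leq\beta(\M)$. The reverse inequality holds because $\x$ is a weak immersion of $M$.
\end{proof}

\begin{lemma}\label{lem:torus}
In every codimension, $\beta(S^1\times S^{n-1})<2\tau_n$.
\end{lemma}

\begin{proof}
Consider $S^1(r)\times S^{n-1}(s)\subset S^{n+1}$ with $r^2=\frac{n-1}{n}$ and $s^2=\frac1n$. Its two principal curvatures differ by $(rs)^{-1}$. Its stereographic projection into $\R^{n+1}\subset\R^{n+m}$ therefore has energy
\[
\Bigl(\frac{n-1}{n}\Bigr)^{n/2}(rs)^{-n}\cdot2\pi rs^{n-1}|S^{n-1}|=2\pi\sqrt{n-1}\,|S^{n-1}| .
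\]
The integrals $I_k=\int_0^\pi\sin^kt\,dt$ decrease in $k$ and satisfy $I_{n-1}I_n=2\pi/n$. Hence $|S^n|/|S^{n-1}|=I_{n-1}>\sqrt{2\pi/n}$. Since $\bigl(\frac{n}{n-1}\bigr)^{n-1}\geq2$, we obtain
\[
2\tau_n>2\sqrt{2\pi}\,\Bigl(\frac{n}{n-1}\Bigr)^{\frac{n-1}{2}}\sqrt{n-1}\,|S^{n-1}|\geq4\sqrt\pi\,\sqrt{n-1}\,|S^{n-1}| .
\]
The claim follows because $4\sqrt\pi>2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $\M$ be the class of smooth manifolds homeomorphic to $X$. By the generalized Schoenflies theorem and the Alexander trick, a connected sum with a manifold homeomorphic to $S^n$ does not change the homeomorphism type. Since $X$ is prime, $\M$ is a prime class.

If no member of $\M$ contains a nonseparating sphere, Theorem~\ref{thm:class} applies. Otherwise, some member has one of the two $S^{n-1}$-bundles over $S^1$ as a summand. Then $X$ is homeomorphic to this bundle, which must be $S^1\times S^{n-1}$ by hypothesis. Lemma~\ref{lem:torus} gives $\beta(\M)<2\tau_n$, and Theorem~\ref{thm:class} applies again.
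\end{proof}

\begin{remark}
The manifolds not diffeomorphic to $S^n$ form a prime class containing $S^1\times S^{n-1}$. Hence the least energy of a nonspherical closed submanifold is attained in every dimension $n\geq3$ and every codimension. Exotic $n$-spheres also form a prime class. If one of them immerses in $\R^{n+m}$, there is therefore an immersed exotic sphere of least energy.
\end{remark}

\subsection{Connected sums}

Call a manifold \emph{nontrivial} if it is not diffeomorphic to $S^n$. To verify assumption (ii) of Theorem~\ref{thm:almost} for a single manifold, we need to know that only finitely many decompositions compete. A related finiteness theorem for minimal submanifolds is proved in \cite{DZ26}.

\begin{lemma}\label{lem:finite}
There exists $\beta_0=\beta_0(n,m)>0$ such that $\beta(M)\geq\beta_0$ for every nontrivial closed connected $M$. Moreover, for each $\Lambda$, the set $\mathcal S(\Lambda)$ of diffeomorphism types of closed connected manifolds with $\beta\leq\Lambda$ and without nonseparating spheres is finite.
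\end{lemma}

\begin{proof}
Every sequence with $\W(\x_j)\to0$ satisfies the assumptions of Theorem~\ref{thm:almost} with $\varepsilon_j=\W(\x_j)$. Its domains therefore cannot all be nontrivial. This gives $\beta_0$, and shows that $\mathcal S(\Lambda)$ is finite for $\Lambda<\beta_0$.

Assume that $\mathcal S(\Lambda-\beta_0/2)$ is finite and that $\mathcal S(\Lambda)$ contains infinitely many distinct types $M_j$. Suppose that $M_j$ is a connected sum of $k\geq2$ nontrivial manifolds $Y_i$ with $\sum_i\beta(Y_i)\leq\Lambda+\beta_0/2$. Then $k\leq\Lambda/\beta_0+1$, and each $Y_i$ lies in $\mathcal S(\Lambda-\beta_0/2)$. This can happen for only finitely many $j$, which we discard.

Choose immersions with $\W(\x_j)\leq\beta(M_j)+1/j$, and pass to a subsequence along which the energies converge to some $b\leq\Lambda$. In any decomposition of $M_j$ with $\sum_i\beta(Y_i)\leq b+\beta_0/2$, at most one summand is nontrivial, so some summand is diffeomorphic to $M_j$. Theorem~\ref{thm:almost} applies with $\eta=\beta_0/2$ and $\varepsilon_j=1/j$. It shows that infinitely many $M_j$ are diffeomorphic, a contradiction. The lemma follows by induction in steps of $\beta_0/2$.
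\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
We may assume that $M$ is nontrivial. Consider the decompositions $M=M_1\#\cdots\#M_k$ into nontrivial summands with $\sum_i\beta(M_i)=\beta(M)$. There is one with $k=1$, and all of them have $k\leq\beta(M)/\beta_0$. Choose one with $k$ maximal.

Fix $i$. By Lemma~\ref{lem:subadditive} and maximality, every decomposition of $M_i$ into at least two nontrivial summands $Y_l$ satisfies $\sum_l\beta(Y_l)>\beta(M_i)$. By Lemma~\ref{lem:finite}, these sums take only finitely many values below $\beta(M_i)+1$. They therefore all exceed $\beta(M_i)+\eta$ for some $\eta>0$. It follows that any minimizing sequence $\x_j$ of immersions of $M_i$ satisfies the assumptions of Theorem~\ref{thm:almost}, with $\varepsilon_j=\W(\x_j)-\beta(M_i)$. Hence $\beta(M_i)$ is attained by an immersion of class $C^{1,\alpha}\cap W^{2,n}$.

Finally, suppose that $k\geq2$, and write $M=M'\#M_k$ with $M'=M_1\#\cdots\#M_{k-1}$. Lemma~\ref{lem:subadditive} gives
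\[
\beta(M)\leq\beta(M')+\beta(M_k)\leq\sum_i\beta(M_i)=\beta(M).
\]
Thus equality holds, and $M'$ is nontrivial because $\beta(M')>0$. The strict inequality in the last assertion of the theorem therefore forces $k=1$.
\end{proof}

\end{document}
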